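\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\newcommand{\BRA}[1]{\langle\!\langle #1\rvert}
\newcommand{\KET}[1]{\lvert #1\rangle\!\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Rp}{{\R_{>0}}}
\newcommand{\Cst}{\mathrm C^*}
\newcommand{\Cont}{\mathrm C}
\newcommand{\Fix}{\mathrm{Fix}}
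\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\diff}{\,\mathrm d}
\newcommand{\lie}[1]{\mathfrak{#1}}
\newcommand{\g}{\lie g}
\newcommand{\p}{\lie p}
\newcommand{\Hils}{\mathcal H}
\newcommand{\Fock}{\mathcal F}
\newcommand{\Rel}{\mathcal R}
\newcommand{\grpd}{\mathcal G}
\newcommand{\Pol}{\widetilde\Omega}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\supp}{supp}

\title{The orbit method for \(\Cst\)-algebras of nilpotent Lie~groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The \(\Cst\)-algebra of a simply connected nilpotent Lie group \(G\) is filtered by the dimension of the coadjoint orbits. We show that each subquotient is a generalized fixed point algebra, spanned by averages of rank one operators over the orbits. It is Morita--Rieffel equivalent to the \(\Cst\)-algebra of the coadjoint foliation, twisted by prequantization and the metaplectic correction. As consequences, we characterize the Fourier transforms of elements of \(\Cst(G)\) for every \(G\), and we prove the conjecture of Raeburn and Rosenberg that all continuous-trace subquotients of \(\Cst(G)\) have trivial Dixmier--Douady class. The results carry over to the algebra of principal symbols on a graded Lie group.
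\end{abstract}

\maketitle

\section{Introduction}
Let \(G\) be a simply connected nilpotent Lie group with Lie algebra \(\g\). Kirillov's orbit method \cite{kirillov} identifies the unitary dual \(\widehat G\) with the space of coadjoint orbits in \(\g^*\), and Brown \cite{brown} proved that this is a homeomorphism. For Abelian \(G\) the Fourier transform gives much more, namely an isomorphism \(\Cst(G)\cong\Cont_0(\g^*)\). This is why classical principal symbols are functions on a sphere bundle. On a homogeneous Lie group the principal symbols form a noncommutative algebra. Ewert \cite{ewert} constructed it as a generalized fixed point algebra for the dilation action on an ideal in \(\Cst(G)\) and computed its spectrum and \(\mathrm K\)-theory. To know the algebra itself, one has to know \(\Cst(G)\) in terms of the geometry of the coadjoint orbits.

The usual approach is to cut \(\widehat G\) into Hausdorff pieces. Puk\'anszky's stratification gives subquotients that are continuous fields, see \cite{ewert}. With Pedersen's finer stratification these fields become trivial \cite{bbl}. Both stratifications depend on a basis of \(\g\), and they do not say how the pieces fit together, even among orbits of the same dimension. Two problems reflect this. The first is to describe the image of \(\Cst(G)\) under the operator-valued Fourier transform. Explicit answers are known for the Heisenberg and thread-like groups \cite{ludwig-turowska}, in dimension at most six \cite{regeiba-ludwig} and for two-step groups \cite{guenther-ludwig}. The description for general \(G\) in \cite{bbl} involves gluing maps whose existence is established abstractly. The second problem is a conjecture that goes back to Raeburn and Rosenberg \cite{raeburn-rosenberg}: every continuous-trace subquotient of \(\Cst(G)\) has trivial Dixmier--Douady class. It was proved for two-step groups by Lipsman and Rosenberg \cite{lipsman-rosenberg} and for some families of higher step in \cite{bbl}. The ideal of flat orbits is treated in \cite{goffeng-kuzmin}.

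In this article we solve both problems for all \(G\). They follow from a description of the subquotient \(A_d\) of \(\Cst(G)\) that belongs to \emph{all} orbits of dimension \(2d\). Its spectrum is in general not Hausdorff. Let \(\Omega_d\subset\g^*\) be the union of these orbits. We construct a continuous field of Hilbert spaces \(\Hils\) over \(\Omega_d\) whose fibre at \(\xi\) carries the irreducible representation attached to the orbit of \(\xi\). Then we show that \(A_d\) is the closed linear span of the operator fields
\begin{equation}\label{eq:average}
O\longmapsto\int_O \lvert u(\xi)\rangle\langle u'(\xi)\rvert\diff\beta(\xi),
\end{equation}
where \(u,u'\) are continuous sections of \(\Hils\) with compact support and \(\beta\) is the Liouville measure. So \(A_d\) is a generalized fixed point algebra in the spirit of \cite{rieffel,meyer}, with the coadjoint orbits in the place of the dilation orbits of \cite{ewert}. We deduce a Morita--Rieffel equivalence
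\begin{equation}\label{eq:morita}
A_d\sim\Cst(\grpd_d,\Sigma_d)
\end{equation}
in Theorem~\ref{thm:main}. Here \(\grpd_d\) is the holonomy groupoid of the foliation of \(\Omega_d\) by coadjoint orbits. The twist \(\Sigma_d\) is built from the characters \(e^{i\xi}\) of the stabilizers and from the Weil representation. No polarization or basis enters the right hand side.

Theorem~\ref{thm:fourier} describes how the algebras \(A_d\) are glued. An operator field over \(\widehat G\) can be evaluated in each representation induced from a character of a connected subgroup \(P\). It comes from \(\Cst(G)\) if and only if these operators are uniform limits of integral operators whose kernels depend continuously on \(P\) and the character. The Raeburn--Rosenberg conjecture is proved in Theorem~\ref{thm:dd}. For the algebra of principal symbols we obtain the analogues of all three results. Its subquotients correspond to foliations of subsets of the sphere \((\g^*\setminus\{0\})/\Rp\).

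The main difficulty is that we have no continuous choice of polarizations on \(\Omega_d\). We therefore use all polarizations at once. They form a space that is proper over \(\Omega_d\). The key step is to show that Lion's intertwining operators \cite{lion}, corrected by a phase, are continuous on this space, also where the intersection of two polarizations jumps. Several ingredients have precedents. Limits of subgroups and polarizations go back to Fell \cite{fell}. They are used in \cite{ludwig,aklss} to count how often a sequence in \(\widehat G\) converges to its limits. For flat orbits, Goffeng and Kuzmin \cite{goffeng-kuzmin} combine Lion's operators with a metaplectic correction to obtain a bundle of representations. Our algebras of integral operators are related to Mohsen's blow-up groupoid \cite{mohsen}. We do not treat exponential solvable groups, for which a limit of irreducible monomial representations is harder to control.

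The contents of the sections are as follows. Section~\ref{sec:monomial} collects facts about monomial representations and coadjoint orbits. The field \(\Hils\) is constructed in Section~\ref{sec:field}. In Section~\ref{sec:foliation} we define the twisted foliation algebra and show that it is Morita--Rieffel equivalent to the algebra spanned by \eqref{eq:average}. Section~\ref{sec:comparison} identifies this algebra with \(A_d\) and describes the Fourier transform of \(\Cst(G)\). The Dixmier--Douady classes and the principal symbols are the subject of Section~\ref{sec:dd}.

\section{Monomial representations}\label{sec:monomial}
In this section we set up notation and prove three estimates on coadjoint orbits. We fix a Euclidean inner product on \(\g\). It determines a Haar measure on \(P=\exp\p\) for each subalgebra \(\p\), and hence an invariant measure on \(G/P\). Inner products on Hilbert spaces are linear in the second variable.

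\subsection{Kirillov theory}
For \(\xi\in\g^*\) let \(b_\xi(X,Y)=\xi([X,Y])\). The radical \(\g_\xi\) of \(b_\xi\) is the Lie algebra of the stabilizer \(G_\xi=\exp\g_\xi\). A \emph{polarization} at \(\xi\) is a subalgebra that is a maximal isotropic subspace for \(b_\xi\). The annihilator of \(\p\) in \(\g^*\) is denoted by \(\p^\perp\).

\begin{definition}
Let \(Z_d\) be the space of pairs \(z=(\p,\lambda)\), where \(\p\subset\g\) is a subalgebra of codimension \(d\) and \(\lambda\in\p^*\) vanishes on \([\p,\p]\). It is a closed subset of a vector bundle over the Grassmannian, and \(G\) acts on it by conjugation. Let \(\chi_z(\exp Y)=e^{i\lambda(Y)}\) for \(Y\in\p\). The \emph{monomial representation} \(\pi_z\) acts by left translation on
\[H_z=\bigl\{v\colon G\to\C \bigm| v(xh)=\chi_z(h)^{-1}v(x)\text{ for }h\in P,\ \abs{v}\in L^2(G/P)\bigr\}.\]
\end{definition}

The group \(G\) is amenable and liminal. We use the following facts, see \cite{kirillov,brown,corwin-greenleaf} and, for the second, \cite{cgg}.
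\begin{enumerate}[label=(K\arabic*)]
\item\label{K1} Polarizations exist at each \(\xi\). The representation \(\pi_z\) is irreducible if and only if \(\p\) is a polarization at some extension \(\xi\) of \(\lambda\). In this case \(P\xi=\xi+\p^\perp\), and the class of \(\pi_z\) only depends on the orbit \(G\xi\). This gives a homeomorphism \(G\backslash\g^*\cong\widehat G\).
\item\label{K2} Each \(\pi_z\) is a direct integral of irreducible representations whose orbits contain an extension of \(\lambda\).
\item\label{K3} An orbit of dimension \(2d\) is a real algebraic subset of \(\g^*\). It is the image of a polynomial embedding of \(\R^{2d}\) whose degree is bounded in terms of \(\dim\g\).
\end{enumerate}

Let \(\widehat G_d\) be the set of orbits of dimension \(2d\) and let \(\Omega_d\subset\g^*\) be their union. Both are locally closed. Let
\[\Pol_d=\{(\xi,\p)\mid \xi\in\Omega_d,\ \p\text{ is a polarization at }\xi\}.\]
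For \(\xi\in\Omega_d\), the polarizations are the isotropic subalgebras of codimension \(d\). This is a closed condition. Hence the projection \(q\colon\Pol_d\to\Omega_d\) is a \emph{proper} surjection.

Let \(Z_d^\circ\) be the set of \(z\in Z_d\) for which \(\pi_z\) is irreducible. Write \(\xi_z\) for the extension of \(\lambda\) that vanishes on the orthogonal complement of \(\p\). As \(\p\) is isotropic, every extension of \(\lambda\) has an orbit of dimension at most \(2d\). By \ref{K1}, equality holds for all extensions if \(z\in Z_d^\circ\) and for none otherwise. In particular, \(Z_d^\circ\) is open and \(z\mapsto(\xi_z,\p)\) is a continuous map \(Z_d^\circ\to\Pol_d\).

\begin{definition}
Let \(I_d\) be the ideal of all elements of \(\Cst(G)\) that vanish at the orbits of dimension less than \(2d\). Set \(A_d=I_d/I_{d+1}\).
\end{definition}

We regard \(A_d\) as an algebra of operator fields over \(\widehat G_d\). By Schur's Lemma, such a field \(a\) acts in every irreducible representation whose orbit is in \(\widehat G_d\), and it commutes with all intertwining operators. We write \(a\) for each of these operators.

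\begin{example}\label{ex:engel}
Let \(\g\) be the Engel algebra with \([X_1,X_2]=X_3\) and \([X_1,X_3]=X_4\). Then \(\Omega_1\) is the set where \((\xi_3,\xi_4)\neq0\). The orbits with \(\xi_4\neq0\) are the parabolic cylinders on which \(\xi_4\) and \(\xi_3^2-2\xi_2\xi_4\) are constant. If the second invariant is \(1\) and \(\xi_4\to0\), they converge to the two planes \(\xi_3=\pm1\), \(\xi_4=0\). So \(\widehat G_1\) is not Hausdorff.
\end{example}

\subsection{The continuous field of monomial representations}
For \(f\in\Cont_c(G)\) let \(f_z(x)=\int_Pf(xh)\chi_z(h)\diff h\). These vectors are dense in \(H_z\), and
\[\langle f_z,f'_z\rangle=\int_G\int_P\overline{f(x)}f'(xh)\chi_z(h)\diff h\diff x\]
is continuous in \(z\). So they generate a continuous field of Hilbert spaces \(H\) over \(Z_d\). The formula shows that \(\norm{f_z}\leq c\norm{f}_\infty\), where \(c\) only depends on a compact set that contains \(\supp f\). It also shows that \(\norm{f_z}\to0\) for \(z\to\infty\), by the Riemann--Lebesgue Lemma and compactness of the Grassmannian. Elements of \(\Cst(G)\) map continuous sections to continuous sections because \(\pi_z(f')f_z=(f'*f)_z\).

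Let \(z_n\to z\). Vectors \(v_n\in H_{z_n}\) \emph{converge} to \(v\in H_z\) if \(\norm{v_n-f_{z_n}}\to\norm{v-f_z}\) for all \(f\). A bounded sequence of operators \(S_n\) between fibres \emph{converges} to \(S\) if \(v_n\to v\) implies \(S_nv_n\to Sv\). It suffices to test this on a set of sequences whose limits span a dense subspace.

For \(g\in G\), a positive multiple of \(v\mapsto v(\,\cdot\,g)\) is a unitary intertwiner
\[\tau_g\colon H_z\to H_{gz}.\]
It is continuous in \((g,z)\) and multiplicative in \(g\). We pull \(H\) back to \(\Pol_d\) and write \(H_{\xi,\p}\) for the fibre over \((\p,\xi|_\p)\).

\subsection{Estimates on coadjoint orbits}
\begin{lemma}\label{lem:displacement}
Let \((\xi_n,\p_n)\to(\xi,\p)\) in \(\Pol_d\) and let \(\eta_n\in\xi_n+\p_n^\perp\) be a bounded sequence. Then \(\eta_n=h_n\xi_n\) for a bounded sequence \(h_n\in P_n\).
\end{lemma}
\begin{proof}
Consider the pairs \((\eta,\p_n)\) with \(\eta\) on the segment from \(\xi_n\) to \(\eta_n\). Their limit points for \(n\to\infty\) have the form \((\eta,\p)\) with \(\eta\in\xi+\p^\perp\). By \ref{K1}, all these pairs form a compact subset of \(\Pol_d\). For \((\eta,\p')\in\Pol_d\) the linear map \(\p'\to\p'^\perp\), \(Y\mapsto\ad^*(Y)\eta\), has kernel \(\g_\eta\) and is therefore onto. So its right inverse of minimal norm is bounded on our compact set. Apply it to \(\eta_n-\xi_n\) along the segment and integrate. This lifts the segment to a path in \(P_n\) of bounded length that starts at the identity.
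\end{proof}

\begin{lemma}\label{lem:volume}
For each compact set \(K\subset\Omega_d\), the number \(m_K=\sup_O\beta(O\cap K)\) is finite.
\end{lemma}
\begin{proof}
The rank of \(b_\xi\) is constant on \(K\). So the Liouville measure on \(O\cap K\) is bounded by a fixed multiple of the Euclidean volume. Compose the embedding in \ref{K3} with a coordinate projection \(\g^*\to\R^{2d}\). By B\'ezout's Theorem, the number of non-degenerate preimages of a point is bounded independently of \(O\). The area formula for the finitely many projections now bounds the volume of \(O\cap K\).
\end{proof}

\begin{lemma}\label{lem:cover}
Let \(L\subset Z_d^\circ\) be compact. There are \(N\in\mathbb N\) and a compact set \(C\subset G\) such that, for each \(z\in Z_d^\circ\), the set \(\{x\in G\mid xz\in L\}\) is covered by at most \(N\) sets \(Cg_iP\) with \(g_iz\in L\).
\end{lemma}
\begin{proof}
Let \(C_0\) be a compact neighbourhood of the identity and let \(K=\{\xi_{z'}\mid z'\in L\}\subset\Omega_d\). By compactness there is \(c>0\) with \(\beta(C_0\eta)\geq c\) for all \(\eta\in K\). Suppose that \(g_iz\in L\) and that the sets \(C_0g_iP\) are disjoint. The point \(\eta_i=\xi_{g_iz}\in K\) lies in \(g_iP\xi_z\) by \ref{K1}. As \(P\) contains the stabilizer of \(\xi_z\), the sets \(C_0\eta_i\) are disjoint. They lie in \(G\xi_z\cap C_0K\), so there are at most \(m_{C_0K}/c\) of them. A maximal family has the required property with \(C=C_0^{-1}C_0\).
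\end{proof}

\section{A continuous field of irreducible representations}\label{sec:field}
We fix \(d\) and write \(\Omega=\Omega_d\) and \(\Pol=\Pol_d\). The goal of this section is to descend the field \(H\) from \(\Pol\) to \(\Omega\).

\subsection{Intertwining operators}
\begin{theorem}[\cite{lion}]\label{thm:lion}
Let \(\p,\p',\p''\) be polarizations at \(\x i\). The integral
\[(F_{\p'\p}v)(x)=\int_{P'/(P\cap P')}v(xh)e^{i\xi(\log h)}\diff h\]
converges for smooth vectors \(v\in H_{\xi,\p}\). For a unique normalization of the positive invariant measure it extends to a unitary intertwiner \(H_{\xi,\p}\to H_{\xi,\p'}\). One has \(F_{\p\p'}F_{\p'\p}=1\). The product \(F_{\p\p''}F_{\p''\p'}F_{\p'\p}\) is a scalar that only depends on the Maslov index of the three Lagrangian subspaces \(\p/\g_\xi\), \(\p'/\g_\xi\), \(\p''/\g_\xi\) of \(\g/\g_\xi\).
\end{theorem}

To cancel this scalar we compare with a linear model. Let \(G^\xi\) be \(\g\times\R\) with the product
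\[(X,t)(Y,t')=\bigl(X+Y,\,t+t'+\tfrac12b_\xi(X,Y)\bigr).\]
For \((\xi,\p)\in\Pol\) let \(S_{\xi,\p}\) be the representation of \(G^\xi\) induced from the character \(e^{it}\) of \(\p\times\R\). It is a Schr\"odinger representation for the symplectic vector space \(V_\xi=\g/\g_\xi\). As before, \(\Cont_c(\g\times\R)\) generates a continuous field \(S\) over \(\Pol\). Theorem~\ref{thm:lion} for \(G^\xi\) gives operators \(F^0_{\p'\p}\colon S_{\xi,\p}\to S_{\xi,\p'}\), whose triple products are the same scalars as for \(F\).

The \(V_\xi\) form a symplectic vector bundle over \(\Omega\). Choose a continuous compatible complex structure \(\mathsf J\) on it. The associated harmonic oscillator has a one-dimensional space of ground states in \(S_{\xi,\p}\). These restrict to Gaussians on the complement \(\mathsf J(\p/\g_\xi)\) of \(\p/\g_\xi\). Let \(\gamma_{\xi,\p}\) be the ground state of norm one that is positive at the identity. This is a continuous section of \(S\). Define \(c_{\p'\p}\in\T\) and \(U_{\p'\p}\colon H_{\xi,\p}\to H_{\xi,\p'}\) by
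\[F^0_{\p'\p}\gamma_{\xi,\p}=c_{\p'\p}\gamma_{\xi,\p'},\qquad U_{\p'\p}=\overline{c_{\p'\p}}\,F_{\p'\p}.\]
The triple products of \(c\) agree with those of \(F^0\), hence with those of \(F\). Therefore,
\begin{equation}\label{eq:cocycle}
U_{\p''\p'}U_{\p'\p}=U_{\p''\p}.
\end{equation}

\subsection{Continuity}
Call two polarizations at \(\xi\) \emph{neighbours} if their sum is a subalgebra in which both have codimension one. The next lemma is a form of Kirillov's induction.

\begin{lemma}\label{lem:chain}
Any two polarizations at \(\xi\in\Omega\) are joined by a chain of at most \(2d\) steps between neighbours.
\end{lemma}
\begin{proof}
We use induction on \(d\). For \(d=0\) the only polarization is \(\g\). Let \(d>0\) and let \(\lie a\) be minimal among the ideals that are not contained in \(\g_\xi\). It contains an ideal of \(\g\) with codimension one in \(\lie a\), and that ideal lies in \(\g_\xi\). So \(\lie a\) is isotropic, and \(\lie h=\{X\mid b_\xi(X,\lie a)=0\}\) is a subalgebra of codimension one that contains \(\lie a\). If a polarization \(\p\) is not contained in \(\lie h\), then \((\p\cap\lie h)+\lie a\) is a polarization contained in \(\lie h\). It is a neighbour of \(\p\), as their sum is \(\p+\lie a\). The polarizations at \(\xi\) inside \(\lie h\) are exactly the polarizations of \(\lie h\) at \(\xi|_{\lie h}\). They have codimension \(d-1\) in \(\lie h\), so the induction hypothesis applies to them.
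\end{proof}

\begin{proposition}\label{prop:continuity}
If \((\xi_n,\p_n)\to(\xi,\p)\) and \((\xi_n,\p'_n)\to(\xi,\p')\) in \(\Pol\), then \(U_{\p'_n\p_n}\to U_{\p'\p}\).
\end{proposition}
\begin{proof}
It suffices to prove convergence along a subsequence. Join \(\p_n\) and \(\p_n'\) by chains as in Lemma~\ref{lem:chain}. Since \(q\) is proper, we may assume that all members of the chains converge to polarizations at \(\xi\). By \eqref{eq:cocycle}, it is then enough to treat the case where \(\p_n\) and \(\p_n'\) are neighbours.

We may also assume that \(\lie k_n=\p_n+\p_n'\) and \(\lie m_n=\p_n\cap\p_n'\) converge to subalgebras \(\lie k\) and \(\lie m\). A subalgebra of codimension one in a nilpotent Lie algebra contains the commutator. So \([\lie k_n,\lie k_n]\subset\lie m_n\). Moreover, \(b_{\xi_n}(\lie k_n,\lie m_n)=0\). Both relations pass to the limit. As \(\p\) is maximal isotropic and \(\lie k\) is strictly larger, \(b_\xi\) turns \(\lie k/\lie m\) into a \emph{symplectic} plane. It contains the lines \(\p/\lie m\) and \(\p'/\lie m\), which may coincide.

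Let \(N_n\) be the Heisenberg group of the symplectic plane \(\lie k_n/\lie m_n\). The maps
\[\exp Y\mapsto(Y+\lie m_n,\xi_n(Y)),\qquad (Y,t)\mapsto(Y+\lie m_n,t)\]
are homomorphisms from \(K_n=\exp\lie k_n\subset G\) and from \(\lie k_n\times\R\subset G^{\xi_n}\) onto \(N_n\). By induction in stages, both \(H_{\xi_n,\p_n}\) and \(S_{\xi_n,\p_n}\) are induced from the Schr\"odinger representation of \(N_n\) for the line \(\p_n/\lie m_n\). The same holds for \(\p_n'\). The integral in Theorem~\ref{thm:lion} shows that \(F_{\p'_n\p_n}\) and \(F^0_{\p'_n\p_n}\) are induced from \emph{the same} operator \(D_n\), namely Lion's operator for the two lines. All this is also true in the limit, with an operator \(D\) that is the identity if \(\p=\p'\).

Choose convergent sequences of unit vectors \(X_n,X_n'\in\lie k_n\) orthogonal to \(\p_n\) and \(\p_n'\), respectively. Restriction to the one-parameter subgroups of \(N_n\) in these directions identifies the two Schr\"odinger representations with \(L^2(\R)\). Then the \(D_n\) become unitaries on \(L^2(\R)\) that implement a convergent sequence in \(\mathrm{SL}_2(\R)\), and \(D\) implements its limit. The Weil representation is continuous. Hence there are \(\mu_n\in\T\) with \(\mu_nD_n\to D\) strongly.

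We check that induction preserves this convergence. For \(f\in\Cont_c(G)\) and \(\zeta\in L^2(\R)\), let \([f,\zeta]_n\in H_{\xi_n,\p_n}\) be the vector given in the representation induced from \(K_n\) by
\[x\mapsto\int_{K_n}f(xk)\,k\cdot\zeta\diff k.\]
Define \([f,\zeta]_n'\) in the same way for \(\p_n'\). Their norms are at most \(c_f\norm\zeta\) with \(c_f\) independent of \(n\), and
\[F_{\p_n'\p_n}[f,\zeta]_n=[f,D_n\zeta]_n'.\]
Let \(z_n=(\p_n,\xi_n|_{\p_n})\). For \(\zeta\in\Cont_c(\R)\) one has \([f,\zeta]_n=(f_n)_{z_n}\) with
\[f_n(x)=\int_\R f(x\exp(-tX_n))\,e^{-it\xi_n(X_n)}\zeta(t)\diff t.\]
These functions converge uniformly and are supported in a fixed compact set. It follows that \(\zeta_n\to\zeta\) in \(L^2(\R)\) implies \([f,\zeta_n]_n\to[f,\zeta]\), and likewise for \(\p_n'\). The vectors \([f,\zeta]\) span a dense subspace. Therefore, \(\mu_nF_{\p_n'\p_n}\to F_{\p'\p}\).

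The group laws of \(G^{\xi_n}\) converge, so the same argument gives \(\mu_nF^0_{\p_n'\p_n}\to F^0_{\p'\p}\). Applying this to the ground states yields \(\mu_nc_{\p_n'\p_n}\to c_{\p'\p}\). Thus
\[U_{\p_n'\p_n}=\overline{\mu_nc_{\p_n'\p_n}}\;\mu_nF_{\p_n'\p_n}\to U_{\p'\p}.\qedhere\]
\end{proof}

\subsection{Descent}
For \(\xi\in\Omega\) let \(\Hils_\xi\) be the Hilbert space obtained by identifying all \(H_{\xi,\p}\) through the operators \(U_{\p'\p}\). It carries the irreducible representation of the orbit \(G\xi\). Call a section of \((\Hils_\xi)_{\xi\in\Omega}\) \emph{continuous} if it gives a continuous section of \(H\) over \(\Pol\).

\begin{proposition}\label{prop:field}
This defines a continuous field of Hilbert spaces \(\Hils\) over \(\Omega\) with \(q^*\Hils=H\).
\end{proposition}
\begin{proof}
The norm of a continuous section is continuous on \(\Omega\), as \(q\) is a quotient map. So we only have to show that the values of continuous sections are dense in each fibre.

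Call a continuous section \(w\) of \(H\) \emph{\(\delta\)-flat} if \(\norm{U_{\p'\p}w(\xi,\p)-w(\xi,\p')}\leq\delta\) for all \(\xi,\p,\p'\). By Proposition~\ref{prop:continuity}, a vector \(v\in\Hils_{\xi_0}\) is a continuous section of \(H\) over the compact set \(q^{-1}(\xi_0)\). Extend it to a continuous section \(w^v\) over \(\Pol\), see \cite[10.1.12]{dixmier}. Since \(q\) is proper and \(U\) is continuous, for each \(\delta>0\) the section \(w^v\) is \(\delta\)-flat over a neighbourhood of \(\xi_0\).

Now let \(w\) be \(\delta\)-flat. For each \(\xi_0\) take \(v=w(\xi_0,\p_0)\) for some \(\p_0\). Over a neighbourhood of \(\xi_0\), the section \(w^v\) is \(\delta/2\)-flat and has distance at most \(2\delta\) from \(w\). A partition of unity on \(\Omega\) gives a global section with these two properties. Iterating, we find a \(0\)-flat section at distance at most \(4\delta\) from \(w\). Apply this to the product of \(w^v\) with a cut-off function at \(\xi_0\). It shows that each \(v\in\Hils_{\xi_0}\) is within \(4\delta\) of the value of a continuous section.
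\end{proof}

Let \(\Rel\) be the space of continuous sections of \(\Hils\) with compact support.

\section{The coadjoint foliation and its generalized fixed point algebra}\label{sec:foliation}
In this section we let a twisted holonomy groupoid act on \(\Hils\). Averaging over this action gives an algebra of operator fields that is Morita--Rieffel equivalent to the twisted groupoid \(\Cst\)-algebra.

\subsection{The twisted holonomy groupoid}
Let \(\grpd=\grpd_d\) be the set of pairs \((\eta,\xi)\) of points of \(\Omega\) in the same orbit, with range \(r(\eta,\xi)=\eta\) and source \(s(\eta,\xi)=\xi\). It carries the quotient topology of the map \(G\times\Omega\to\grpd\), \((g,\xi)\mapsto(g\xi,\xi)\). In general this is finer than the topology from \(\Omega\times\Omega\), as Example~\ref{ex:engel} shows. The \(\g_\xi\) form a vector bundle over \(\Omega\). So the quotient map is open and
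\begin{equation}\label{eq:chart}
(X,\xi)\mapsto(g_0\exp(X)\xi,\xi)
\end{equation}
is a chart, for \(\xi\in\Omega\) near \(\xi_0\) and \(X\) near \(0\) in a complement of \(\g_{\xi_0}\). Hence \(\grpd\) is a second countable, locally compact, Hausdorff principal groupoid, and the Liouville measures form a Haar system. As the orbits are simply connected, \(\grpd\) is the holonomy groupoid of the coadjoint foliation.

Let \(\Fock_\xi\) be the Fock space of \((V_\xi,\mathsf J)\) with its irreducible representation of \(G^\xi\). Consider the triples \((g,\xi,W)\), where \(W\colon\Fock_\xi\to\Fock_{g\xi}\) is a unitary that implements the symplectic map \(\Ad(g)\colon V_\xi\to V_{g\xi}\). They form a central extension \(\widetilde\Sigma\) of the action groupoid \(G\ltimes\Omega\) by \(\T\). For \(h=\exp Y\in G_\xi\), let \(\omega_\xi(h)\) be the exponential of the image of \(\ad(Y)\in\lie{sp}(V_\xi)\) under the Weil representation on \(\Fock_\xi\).

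\begin{definition}
Let \(\Sigma=\Sigma_d\) be the quotient of \(\widetilde\Sigma\) by the closed normal subgroup bundle of the triples
\begin{equation}\label{eq:kernel}
\bigl(h,\xi,e^{i\xi(\log h)}\omega_\xi(h)\bigr),\qquad h\in G_\xi.
\end{equation}
It is a twist over \(\grpd\), that is, a central extension of \(\grpd\) by \(\T\).
\end{definition}

\begin{lemma}\label{lem:action}
There is a continuous action of \(\Sigma\) on \(\Hils\) by unitary \(G\)-intertwiners \(T(\sigma)\colon\Hils_{s\sigma}\to\Hils_{r\sigma}\) with \(T(\mu\sigma)=\mu T(\sigma)\) for \(\mu\in\T\).
\end{lemma}
\begin{proof}
Identify \(S_{\xi,\p}\) with \(\Fock_\xi\) by the intertwiner that maps \(\gamma_{\xi,\p}\) to the vacuum vector. Then the operators \(\overline{c_{\p'\p}}F^0_{\p'\p}\) become the identity. Transport along \(\Ad(g)\) gives a unitary \(\tau^0_g\colon S_{\xi,\p}\to S_{g\xi,g\p}\). So for each \(\p\), the operators \(\tau_g\) and \(\tau_g^0\) define unitaries
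\[T_g^\p\colon\Hils_\xi\to\Hils_{g\xi},\qquad W_g^\p\colon\Fock_\xi\to\Fock_{g\xi}.\]
The integral formula shows that \(\tau_g\) commutes with \(F\) and that \(\tau_g^0\) commutes with \(F^0\). Hence replacing \(\p\) by \(\p'\) multiplies both \(T_g^\p\) and \(W_g^\p\) by \(\overline{c_{\p'\p}}\,c_{g\p',g\p}\). Thus
\[T(g,\xi,\mu W_g^\p)=\mu T_g^\p\]
is well defined on \(\widetilde\Sigma\). It is multiplicative because \(\tau\) and \(\tau^0\) are. It is continuous because \(\p\) can be chosen convergent along a subsequence.

Let \(h\in G_\xi\subset P\). Then \(\tau_h\) is the scalar \(e^{-i\xi(\log h)}\). Moreover, \(W_h^\p=\omega_\xi(h)\), since the identity component of the stabilizer of a Lagrangian subspace acts in the Schr\"odinger model by transport \cite{lion-vergne}. So \(T\) is trivial on the triples \eqref{eq:kernel}.
\end{proof}

Call a function \(k\) on \(\Sigma\) \emph{equivariant} if \(k(\mu\sigma)=\mu k(\sigma)\) for \(\mu\in\T\). Let \(\Sigma_\xi=s^{-1}(\xi)\) and let \(L^2(\Sigma_\xi)\) be the space of equivariant functions on it that are square-integrable for \(\beta\). The algebra \(\Cst(\grpd,\Sigma)\) is the completion of the equivariant functions in \(\Cont_c(\Sigma)\). Its regular representation on \(L^2(\Sigma_\xi)\) is
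\[(\lambda_\xi(k)\varphi)(\sigma)=\int k(\sigma\rho^{-1})\varphi(\rho)\diff\beta(r\rho).\]
The groupoid \(\grpd\) is principal and has closed orbits. By \cite{muhly-williams,clark-anhuef}, the \(\lambda_\xi\) are irreducible, every irreducible representation is equivalent to one of them, and two of them are equivalent if and only if they belong to the same orbit.

\subsection{The Morita--Rieffel equivalence}
For \(u\in\Rel\) define \(\BRA u\colon\Hils_\xi\to L^2(\Sigma_\xi)\) and its adjoint \(\KET u\) by
\[(\BRA uv)(\sigma)=\langle u(r\sigma),T(\sigma)v\rangle,\qquad \KET u\varphi=\int\varphi(\sigma)T(\sigma)^{-1}u(r\sigma)\diff\beta(r\sigma).\]
Their norms are at most \(m_{\supp u}^{1/2}\norm u_\infty\) by Lemma~\ref{lem:volume}. The composite \(\KET u\BRA{u'}\) is the operator field \eqref{eq:average} over \(\widehat G_d\). In the other order, \(\BRA u\circ\KET{u'}\) is convolution with the continuous equivariant function
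\[k_{u,u'}(\sigma)=\langle u(r\sigma),T(\sigma)u'(s\sigma)\rangle.\]
This function need not have compact support, because an orbit can return to \(\supp u\) after a long excursion. The next lemma says that such different sheets of an orbit are asymptotically orthogonal.

\begin{lemma}\label{lem:orthogonal}
For \(u,u'\in\Rel\), the function \(k_{u,u'}\) vanishes at infinity.
\end{lemma}
\begin{proof}
Otherwise there is a sequence \(\sigma_n\) that leaves every compact set and satisfies \(\abs{k_{u,u'}(\sigma_n)}\geq\delta>0\). Let \(\xi_n=s\sigma_n\) and \(g_n\xi_n=r\sigma_n\), and choose polarizations \(\p_n\) at \(\xi_n\). We may assume that \((\xi_n,\p_n)\) and \((g_n\xi_n,g_n\p_n)\) converge in \(\Pol\). Let \(z_n=(\p_n,\xi_n|_{\p_n})\). In the models \(H_{z_n}\) and \(H_{g_nz_n}\), the operator \(T(\sigma_n)\) is a multiple of \(\tau_{g_n}\). The convergent sequences \(u(g_n\xi_n)\) and \(u'(\xi_n)\) can be approximated, for large \(n\), by \(f_{g_nz_n}\) and \(f'_{z_n}\) with fixed \(f,f'\in\Cont_c(G)\). For a good enough approximation, \(\langle f_{g_nz_n},\tau_{g_n}f'_{z_n}\rangle\neq0\) for large \(n\). Comparing supports, we see that \((\supp f)g_nP_n\) meets \((\supp f')P_n\). So \(g_n=x_nh_n\) with \(x_n\) bounded and \(h_n\in P_n\).

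Now \(h_n\xi_n=x_n^{-1}g_n\xi_n\) is a bounded sequence in \(\xi_n+\p_n^\perp\). By Lemma~\ref{lem:displacement} we may replace \(h_n\) by a bounded sequence without changing \(h_n\xi_n\). Thus \((g_n\xi_n,\xi_n)\) stays in a compact subset of \(\grpd\), which is a contradiction.
\end{proof}

\begin{definition}
The \emph{generalized fixed point algebra} \(\Fix_d\) is the closed linear span of the operator fields \(\KET u\BRA{u'}\) for \(u,u'\in\Rel\), in the supremum norm over \(\widehat G_d\).
\end{definition}

\begin{proposition}\label{prop:morita}
The space \(\Fix_d\) is a liminal \(\Cst\)-algebra that is Morita--Rieffel equivalent to \(\Cst(\grpd,\Sigma)\). Its irreducible representations are the evaluations at the orbits in \(\widehat G_d\), and these are pairwise inequivalent. Each element of \(\Fix_d\) maps \(\Rel\) into itself.
\end{proposition}
\begin{proof}
Let \(K\subset\Omega\) be compact. For an equivariant function \(k\) supported in \(r^{-1}(K)\cap s^{-1}(K)\), the Schur test gives \(\norm{\lambda_\xi(k)}\leq m_K\norm k_\infty\). So Lemma~\ref{lem:orthogonal} shows that \(k_{u,u'}\in\Cst(\grpd,\Sigma)\). For equivariant \(k\in\Cont_c(\Sigma)\) and \(u\in\Rel\), the section \((u*k)(\xi)=\KET u(k|_{\Sigma_\xi})\) lies in \(\Rel\) and satisfies \(\KET u\circ\lambda_\xi(k)=\KET{u*k}\). Hence the closure of \(\{\KET u\mid u\in\Rel\}\) is a Hilbert \(\Cst(\grpd,\Sigma)\)-module whose algebra of compact operators is \(\Fix_d\).

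The module is full, since no \(\lambda_\xi\) vanishes on all \(k_{u,u}\). The ranges of the operators \(\KET u\) span a dense subspace of \(\Hils_\xi\). So the module induces \(\lambda_\xi\) to the evaluation on \(\Hils_\xi\). This determines the spectrum. The operators \eqref{eq:average} are compact, so \(\Fix_d\) is liminal.

Finally, \(\KET u\BRA{u'}u''=u*k_{u',u''}\) for \(u''\in\Rel\). This section is continuous by Lemma~\ref{lem:orthogonal} and the estimate \(\norm{u*k}_\infty\leq m_{\supp u}\norm u_\infty\norm k_\infty\). The last claim follows by taking uniform limits.
\end{proof}

We need a criterion for membership in \(\Fix_d\). It is modelled on the fact that an operator is compact if it maps weakly null sequences to null sequences. Call a bounded sequence \(v_n\in\Hils_{\xi_n}\) \emph{evanescent} if
\[\sup_{\sigma\in\Sigma_{\xi_n}}\abs{\langle u(r\sigma),T(\sigma)v_n\rangle}\to0\qquad\text{for all }u\in\Rel.\]
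Here \(\xi_n\) is any sequence in \(\Omega\).

\begin{lemma}\label{lem:criterion}
Let \(a\) be a bounded operator field over \(\widehat G_d\) with \(a\Rel\subset\Rel\). Suppose that \(\norm{av_n}\to0\) for every evanescent sequence. Then \(a\in\Fix_d\).
\end{lemma}
\begin{proof}
We have \(a\Fix_d\subset\Fix_d\), as \(a\KET u=\KET{au}\). Let \((e_n)\) be an increasing approximate unit of the separable algebra \(\Fix_d\). For \(u\in\Rel\), the functions \(\xi\mapsto\langle u(\xi),(1-e_n)u(\xi)\rangle\) are continuous by Proposition~\ref{prop:morita} and decrease to zero. By Dini's Theorem, \(\norm{(1-e_n)u}_\infty\to0\). Since \(e_n\) commutes with \(T\), the sequence \((1-e_n)v_n\) is evanescent for every choice of unit vectors \(v_n\in\Hils_{\xi_n}\). So \(\norm{a(1-e_n)}\to0\).
\end{proof}

\section{Comparison with the group \(\Cst\)-algebra}\label{sec:comparison}
We now show that \(A_d=\Fix_d\). The proof applies to a larger class of operator fields, and this leads to the description of the Fourier transform.

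\subsection{Fields of integral operators}
\begin{definition}
For \(k\in\Cont_c(G\times Z_d)\) and \(z\in Z_d\), define an operator \(a_z\) on \(H_z\) by
\begin{equation}\label{eq:integral}
(a_zv)(x)=\int_Gk(y,xz)\,v(y^{-1}x)\diff y.
\end{equation}
Let \(B_d\) be the closure of these fields in the norm \(\sup_{z\in Z_d}\norm{a_z}\).
\end{definition}

The operator \eqref{eq:integral} has the integral kernel \(\int_Pk(xhy^{-1},xz)\chi_z(h)\diff h\). For a bounded continuous function \(\varphi\) on \(Z_d\), let \(M(\varphi)\) act on \(H_z\) by multiplication with \(x\mapsto\varphi(xz)\). Then \(B_d\) is the closed linear span of \(M(\varphi)\pi(f)\) for \(\varphi\in\Cont_0(Z_d)\) and \(f\in\Cont_c(G)\). So it is the image of \(\Cont_0(Z_d)\rtimes G\). Let \(B_d^+\) be the \(\Cst\)-algebra obtained by allowing \(\varphi=1\) as well. We will see that \(B_d^+=B_d\).

The elements of \(B_d^+\) commute with the operators \(\tau_g\). They preserve continuous sections of \(H\), because \(M(\varphi)f_z=(\varphi(\,\cdot\,z)f)_z\). For \(\psi\in\Cont_c(G)\) let \(\psi^z\) be the operator on \(H_z\) that multiplies with \(x\mapsto\int_P\psi(xh)\diff h\).

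\begin{lemma}\label{lem:compact}
For \(a\in B_d^+\) and \(\psi\in\Cont_c(G)\), the field \(a_z\psi^z\) is a uniform limit of finite sums of fields \(\lvert w(z)\rangle\langle w'(z)\rvert\), where \(w,w'\) are continuous sections of \(H\) that vanish at infinity. In particular, \(z\mapsto\norm{a_z\psi^z}\) lies in \(\Cont_0(Z_d)\).
\end{lemma}
\begin{proof}
It suffices to consider \(a=\pi(f)\). For \(\Phi\in\Cont_c(G\times G)\) let
\[(\Phi_zv)(x)=\int_G\int_P\Phi(xh,y)\chi_z(h)v(y)\diff h\diff y.\]
Then \(\norm{\Phi_z}\leq c\norm\Phi_\infty\) with \(c\) depending only on a compact set that contains \(\supp\Phi\). The function \(\Phi(x,y)=f(xy^{-1})\psi(y)\) gives \(\pi_z(f)\psi^z\). It is a uniform limit, with supports in a fixed compact set, of sums of functions \(f'(x)\overline{f''(y)}\). These give the fields \(\lvert f'_z\rangle\langle f''_z\rvert\).
\end{proof}

For a compact set \(C\subset G\) there is \(\psi\geq0\) with \(\psi^z\geq1\) on \(CP\) for all \(z\). As \(\tau_g\) carries functions supported in \(CgP\) to functions supported in \(CgPg^{-1}\), we get
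\begin{equation}\label{eq:local}
\norm{a_z1_{CgP}}\leq\norm{a_{gz}\psi^{gz}},\qquad \norm{1_{CgP}\,a_zv}\leq\norm{\psi^{gz}a_{gz}\tau_gv}.
\end{equation}
The next lemma passes from these local norms to global ones. It uses a F\o lner partition of unity, as is usual for band-dominated operators.

\begin{lemma}\label{lem:localization}
Let \(Z'\subset Z_d\) be open and \(G\)-invariant, and let \(a\in B_d^+\) vanish outside \(Z'\). Then \(a\) is a norm limit of fields \(aM(\varphi)\) with \(\varphi\in\Cont_c(Z')\). In particular, \(B_d^+=B_d\).
\end{lemma}
\begin{proof}
Let \(\theta\in\Cont_c(G)\) have \(L^2\)-norm one and support \(C\). For \(z\in Z_d\) set
\[\theta_g(x)=\Bigl(\int_P\abs{\theta(xhg^{-1})}^2\diff h\Bigr)^{1/2}.\]
This only depends on \(xP\) and \(gP\), and it vanishes unless \(x\in CgP\). By unimodularity and the triangle inequality in \(L^2(P)\),
\[\int_{G/P}\theta_g(x)^2\diff g=1,\qquad\int_{G/P}\abs{\theta_g(y^{-1}x)-\theta_g(x)}^2\diff g\leq\norm{\theta(y^{-1}\,\cdot\,)-\theta}_2^2.\]
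So \(\Theta v=(\theta_gv)_g\) is an isometry \(H_z\to L^2(G/P)\otimes H_z\). It commutes with \(M(\varphi)\), and it commutes with \(\pi_z(y)\) up to an error of norm at most \(\norm{\theta(y^{-1}\,\cdot\,)-\theta}_2\). Let \(\varepsilon>0\). Since \(G\) is amenable, we can choose \(\theta\) such that \(\norm{\Theta a_z-(1\otimes a_z)\Theta}\leq\varepsilon\) for all \(z\).

Choose \(\psi\) for \(C\) as in \eqref{eq:local}. The set \(L=\{z\mid\norm{a_z\psi^z}\geq\varepsilon\}\) is a compact subset of \(Z'\) by Lemma~\ref{lem:compact}. Take \(\varphi\in\Cont_c(Z')\) with \(0\leq\varphi\leq1\) and \(\varphi=1\) on \(CL\). Let \(v=M(1-\varphi)v'\) for a unit vector \(v'\in H_z\). If \(gz\in L\), then \(v\) vanishes on \(CgP\) and so \(\theta_gv=0\). Otherwise \(\norm{a_z\theta_gv}\leq\varepsilon\norm{\theta_gv}\) by \eqref{eq:local}. Hence
\[\norm{a_zv}=\norm{\Theta a_zv}\leq\varepsilon+\norm{(1\otimes a_z)\Theta v}\leq2\varepsilon.\]
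For the last claim take \(Z'=Z_d\) and note that \(B_d^+M(\varphi)\subset B_d\).
\end{proof}

\begin{proposition}\label{prop:inclusion}
Let \(a\in B_d\) vanish outside \(Z_d^\circ\). Suppose that on \(Z_d^\circ\) it is given by an operator field over \(\widehat G_d\). Then this field belongs to \(\Fix_d\).
\end{proposition}
\begin{proof}
We verify the conditions of Lemma~\ref{lem:criterion}. As \(a\) preserves continuous sections of \(H\), it maps \(\Rel\) into itself. Let \(v_n\in\Hils_{\xi_n}\) be evanescent. Choose polarizations at the \(\xi_n\) to view \(v_n\) as a vector in \(H_{z_n}\) with \(z_n\in Z_d^\circ\). By Lemma~\ref{lem:localization} for \(a^*\), it suffices to show that \(\norm{M(\varphi)av_n}\to0\) for \(\varphi\in\Cont_c(Z_d^\circ)\).

Apply Lemma~\ref{lem:cover} to \(L=\supp\varphi\). Together with \eqref{eq:local}, it gives elements \(g_n\) with \(z_n'=g_nz_n\in L\) and
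\[\norm{M(\varphi)av_n}\leq N\norm\varphi_\infty\norm{\psi^{z_n'}a_{z_n'}\tau_{g_n}v_n},\]
where \(N\) and \(\psi\) do not depend on \(n\). By Lemma~\ref{lem:compact} for \(a^*\), it is now enough to show that
\[\langle w(z_n'),\tau_{g_n}v_n\rangle\to0\]
for each continuous section \(w\) of \(H\). We may assume that \(z_n'\) converges in \(L\). Then \(\eta_n=\xi_{z_n'}\) converges in \(\Omega\) and lies in the orbit of \(\xi_n\). By Proposition~\ref{prop:field}, \(w(z_n')\in\Hils_{\eta_n}\) is a convergent sequence in \(\Hils\). So it can be approximated, for large \(n\), by \(u(\eta_n)\) with \(u\in\Rel\). By Schur's Lemma, \(\tau_{g_n}v_n=T(\sigma_n)v_n\) for some \(\sigma_n\) from \(\xi_n\) to \(\eta_n\). The claim follows as \(v_n\) is evanescent.
\end{proof}

\subsection{The subquotients and the Fourier transform}
\begin{theorem}\label{thm:main}
Let \(G\) be a simply connected nilpotent Lie group and \(d\geq0\). Then \(A_d=\Fix_d\) as algebras of operator fields over \(\widehat G_d\). Hence \(A_d\) is Morita--Rieffel equivalent to \(\Cst(\grpd_d,\Sigma_d)\), and the equivalence induces the identity on the space of orbits.
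\end{theorem}
\begin{proof}
Let \(a\in I_d\). The field \((\pi_z(a))_{z\in Z_d}\) lies in \(B_d^+=B_d\). For \(z\notin Z_d^\circ\), the representation \(\pi_z\) is a direct integral over orbits of dimension less than \(2d\) by \ref{K2}. So \(\pi_z(a)=0\). Proposition~\ref{prop:inclusion} yields \(A_d\subset\Fix_d\).

By Proposition~\ref{prop:morita}, \(\Fix_d\) is liminal and its irreducible representations are the evaluations at the orbits. Their restrictions to \(A_d\) are irreducible and pairwise inequivalent. The Stone--Weierstrass Theorem for postliminal algebras \cite[11.1.6]{dixmier} gives \(A_d=\Fix_d\).
\end{proof}

Let \(a=(a_\pi)_{\pi\in\widehat G}\) be a bounded Borel field of operators, see \cite[\S8]{dixmier}. It acts in every separable unitary representation of \(G\) through the direct integral decomposition. In particular, it gives an operator \(a_z\) on each \(H_z\). Let \(2d_{\max}\) be the largest dimension of a coadjoint orbit.

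\begin{theorem}\label{thm:fourier}
A bounded Borel field \(a\) over \(\widehat G\) is the Fourier transform of an element of \(\Cst(G)\) if and only if, for each \(d=0,\ldots,d_{\max}\), the field \((a_z)_{z\in Z_d}\) is a uniform limit of fields of the form \eqref{eq:integral}.
\end{theorem}
\begin{proof}
The condition is necessary because \(B_d^+=B_d\). Suppose that \(a\) satisfies it and vanishes at all orbits of dimension less than \(2d\). For \(d=0\) the latter is no restriction. By \ref{K2}, \(a_z=0\) for \(z\in Z_d\setminus Z_d^\circ\). Proposition~\ref{prop:inclusion} and Theorem~\ref{thm:main} give \(a'\in I_d\) that agrees with \(a\) on \(\widehat G_d\). Then \(a-a'\) satisfies the condition and vanishes at all orbits of dimension less than \(2d+2\). After the step \(d=d_{\max}\) we arrive at the zero field.
\end{proof}

\begin{example}
For \(d=0\) the condition says that \(a\) is a \(\Cont_0\)-function on the space of characters. For the three-dimensional Heisenberg group there is one more condition. The space \(Z_1\) consists of the planes through the centre and their linear functionals. The set \(Z_1^\circ\) is where the central character is non-trivial. So the condition for \(d=1\) prescribes the behaviour of the Schr\"odinger representations as the central character tends to the trivial one. This is the type of condition found in \cite{ludwig-turowska}.
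\end{example}

\section{Dixmier--Douady classes and principal symbols}\label{sec:dd}
In this section we prove the conjecture of Raeburn and Rosenberg. Then we pass from \(\Cst(G)\) to the generalized fixed point algebra of the dilations.

\subsection{Continuous-trace subquotients}
\begin{theorem}\label{thm:dd}
Let \(G\) be a connected nilpotent Lie group and let \(A\) be a subquotient of \(\Cst(G)\) with continuous trace. Then the Dixmier--Douady class of \(A\) is zero. Equivalently, \(A\) is Morita--Rieffel equivalent to \(\Cont_0(\widehat A)\).
\end{theorem}
\begin{proof}
As \(\Cst(G)\) is a quotient of the \(\Cst\)-algebra of the universal cover, we may assume that \(G\) is simply connected. The spectrum \(Y=\widehat A\) is a locally closed Hausdorff subset of \(\widehat G\). By Fell's condition, for each \(O\in Y\) there is \(a\in\Cst(G)\) that is a projection of rank one at all points of \(Y\) near \(O\).

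\emph{The dimension of the orbits is locally constant on \(Y\).} Let \(O_n\to O\) in \(Y\) with \(\dim O_n=2d\). After passing to a subsequence, there are \(\xi_n\in O_n\) converging to \(\xi\in O\) and polarizations \(\p_n\) at \(\xi_n\) converging to a subalgebra \(\p\). Then \(z_n=(\p_n,\xi_n|_{\p_n})\) converges to \(z=(\p,\xi|_\p)\) in \(Z_d\). Since \(\xi_n+\p_n^\perp\subset O_n\), the orbit of each \(\eta\in\xi+\p^\perp\) is a limit of \((O_n)\). For \(\eta\) near \(\xi\) this orbit lies in \(Y\), because \(Y\) is open in its closure. It is then equal to \(O\), as \(Y\) is Hausdorff. Since \(O\) is algebraic, it contains all of \(\xi+\p^\perp\). By \ref{K2}, \(\pi_z\) is a multiple of the representation of \(O\). The operators \(\pi_{z_n}(a)\) have rank one for large \(n\) and converge to \(\pi_z(a)\). So the multiplicity is one. Hence \(z\in Z_d^\circ\) and \(\dim O=2d\).

We may therefore assume that \(Y\subset\widehat G_d\). Let \(\Omega_Y\subset\Omega_d\) be the preimage of \(Y\).

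\emph{Over \(\Omega_Y\), the groupoid \(\grpd\) has the topology from \(\Omega_Y\times\Omega_Y\).} Let \(\xi_n\to\xi\) and \(\eta_n\to\eta\) in \(\Omega_Y\), and let \(\sigma_n\in\Sigma\) go from \(\xi_n\) to \(\eta_n\). Then \(\xi\) and \(\eta\) lie in the same orbit \(O\), as \(Y\) is Hausdorff. Take \(a\) for \(O\) as above, and choose \(u,u'\in\Rel\) with \(au(\eta)\neq0\) and \(au'(\xi)\neq0\). Since \(a\) has rank one, we have for large \(n\)
\[\abs{k_{au,au'}(\sigma_n)}=\norm{au(\eta_n)}\,\norm{au'(\xi_n)}.\]
This has a non-zero limit. By Lemma~\ref{lem:orthogonal}, the \(\sigma_n\) stay in a compact set. So \((\eta_n,\xi_n)\to(\eta,\xi)\) in \(\grpd\).

\emph{The map \(\Omega_Y\to Y\) has a continuous section.} Let \(\xi_0\in\Omega_Y\), let \(\lie c\) be a complement of \(\g_{\xi_0}\) in \(\g\), and let \(E=\xi_0+\lie c^\perp\). The map \(\lie c\times E\to\g^*\), \((X,\xi)\mapsto\exp(X)\xi\), is a local diffeomorphism at \((0,\xi_0)\). So \(E\cap\Omega_Y\to Y\) is open near \(\xi_0\). It is also injective near \(\xi_0\). Indeed, let \(\xi_n,\eta_n\in E\cap\Omega_Y\) lie in the same orbit and converge to \(\xi_0\). The previous step and the chart \eqref{eq:chart} give \(\eta_n=\exp(X_n)\xi_n\) with \(X_n\to0\) in \(\lie c\). Hence \(X_n=0\) for large \(n\). Thus local sections exist.

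Let \(\kappa_1,\kappa_2\) be two sections over an open set. By the previous step and \eqref{eq:chart}, we can locally write \(\kappa_2=g\kappa_1\) with a continuous function \(g\) to \(G\). Two such functions differ by \(\exp X\) for a continuous section \(X\) of the bundle \(\g_{\kappa_1}\). They are interpolated by \(g\exp(\varphi X)\) for any continuous \(\varphi\) with values in \([0,1]\). Patching along a countable, locally finite cover gives such a function \(g\) on the whole open set. Now \(\kappa_1\) and \(\kappa_2\) are interpolated by \(\exp(\varphi\log g)\kappa_1\). The same patching yields a global section \(\kappa\colon Y\to\Omega_Y\).

\emph{Conclusion.} The algebra \(A\) preserves the continuous sections of the field \(\kappa^*\Hils\) over \(Y\). Near each point, the local projection \(a\) of rank one is therefore of the form \(\lvert u\rangle\langle u\rvert\) for a continuous section \(u\). So \(a'aa''^*=\lvert a'u\rangle\langle a''u\rvert\) locally for \(a',a''\in A\). These elements span a dense subspace in each fibre. By a partition of unity, \(A\) is the algebra of compact operators on \(\kappa^*\Hils\). Its Dixmier--Douady class vanishes.
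\end{proof}

\subsection{The algebra of principal symbols}
Let \(G\) be a homogeneous Lie group and let \(J_G\subset\Cst(G)\) be the kernel of the trivial representation. Let \(\overline{\Rel_G}\subset J_G\) be the continuously square-integrable subspace for the dilations from \cite{ewert}. It contains the Schwartz functions with integral zero. Set \(\Sym=\Fix^{\Rp}(J_G,\overline{\Rel_G})\). We use the following results from \cite[Sections~5, 6 and~8]{ewert}. The algebra \(\Sym\) is the \(\Cst\)-closure of the operators of type \(0\), and the algebra of principal symbols on \(G\) is \(\Cont_0(G,\Sym)\). Moreover, \(\Sym\) is Morita--Rieffel equivalent to \(J_G\rtimes\Rp\), and all ideals of this crossed product come from invariant ideals of \(J_G\). The spectrum of \(\Sym\) is \((\widehat G\setminus\{\pi_{\mathrm{triv}}\})/\Rp\).

Let \(\Sym_d\) be the subquotient of \(\Sym\) for the orbits of dimension \(2d\). The algebra \(\Sym_0\) consists of the continuous functions on the sphere in \([\g,\g]^\perp\). For \(d\geq1\), the dilations act freely and properly on \(\Omega_d\) and preserve the symplectic forms. So we can choose \(\mathsf J\) invariant. Transport of structure then gives actions on \(\Hils\), \(\grpd_d\) and \(\Sigma_d\). The quotient \(\grpd_d/\Rp\) is the holonomy groupoid of a foliation of the subset \(\Omega_d/\Rp\) of the sphere.

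\begin{theorem}\label{thm:symbols}
Let \(G\) be a homogeneous Lie group.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item For \(d\geq1\), the algebra \(\Sym_d\) is Morita--Rieffel equivalent to \(\Cst(\grpd_d/\Rp,\Sigma_d/\Rp)\).
\item Every continuous-trace subquotient of \(\Sym\) has trivial Dixmier--Douady class.
\end{enumerate}
\end{theorem}
\begin{proof}
The algebra \(\Sym_d\) is Morita--Rieffel equivalent to \(A_d\rtimes\Rp\). The dilations preserve the Haar system and are compatible with \(T\). So the bimodule from Proposition~\ref{prop:morita} is equivariant. By Theorem~\ref{thm:main} and \cite{combes}, \(A_d\rtimes\Rp\) is equivalent to \(\Cst(\grpd_d,\Sigma_d)\rtimes\Rp\), which is the twisted \(\Cst\)-algebra of \(\grpd_d\rtimes\Rp\). As the action on \(\Omega_d\) is free and proper, this twisted groupoid is equivalent to the quotient. The first claim follows from the equivalence theorem in \cite{renault}.

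A continuous-trace subquotient of \(\Sym\) is equivalent to \(B=A\rtimes\Rp\) for an invariant subquotient \(A\) of \(J_G\). All ideals of \(B\) are invariant under the dual action of \(\R\). An action of \(\R\) on a separable continuous-trace algebra that is trivial on the spectrum is implemented by unitary multipliers \cite[\S0]{raeburn-rosenberg}. By Takai duality, \(A\) is therefore Morita--Rieffel equivalent to \(B\rtimes\R\cong B\otimes\Cont_0(\R)\). Theorem~\ref{thm:dd} shows that this algebra has trivial Dixmier--Douady class. Restricting to \(\widehat B\times\{0\}\) gives the second claim.
\end{proof}

Finally, Theorem~\ref{thm:fourier} also characterizes the principal symbols among all homogeneous operator fields. The argument is in the spirit of Landstad duality, compare the crossed product description of \(J_G\) in \cite{cren}.

\begin{corollary}
Let \(G\) be a graded Lie group with a positive Rockland operator \(R\). A bounded, dilation invariant Borel field \(a\) over \(\widehat G\setminus\{\pi_{\mathrm{triv}}\}\) belongs to \(\Sym\) if and only if
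\begin{enumerate}[label=\textup{(\alph*)}]
\item for all \(\varphi\in\Cont_c^\infty(\Rp)\), the fields \(a\varphi(R)\) and \(a^*\varphi(R)\), extended by zero, satisfy the condition in Theorem~\ref{thm:fourier}, and
\item the map \(t\mapsto R^{it}aR^{-it}\) is norm continuous on \(\R\).
\end{enumerate}
\end{corollary}
\begin{proof}
By Hulanicki's Theorem \cite[\S4.5]{fischer-ruzhansky}, \(\varphi(R)\) is a Schwartz function. Its integral is zero, so it lies in \(\overline{\Rel_G}\). As \(R\) is injective in all non-trivial irreducible representations, the products \(\varphi(R)J_G\) span a dense subspace of \(J_G\). So by Theorem~\ref{thm:fourier}, (a) says that \(a\) is a multiplier of \(J_G\). This holds for \(a\in\Sym\). An operator \(a\) of type \(0\) is bounded on the homogeneous Sobolev spaces \cite[\S4.4]{fischer-ruzhansky}. Hence \(R^\zeta aR^{-\zeta}\) is bounded and holomorphic for \(\zeta\) in a strip around the imaginary axis. This gives (b), which passes to norm limits.

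Conversely, let \(a\) satisfy (a) and (b). Convolve the map in (b) with an approximate unit whose Fourier transforms have compact support. This approximates \(a\) in norm by invariant multipliers with the following property: for each \(\varphi\) there is \(\varphi'\in\Cont_c^\infty(\Rp)\) with \(a\varphi(R)=\varphi'(R)a\varphi(R)\). We may assume that \(a\) has this property. Then \(a\varphi(R)\in\overline{\Rel_G}\cdot J_G=\overline{\Rel_G}\) by \cite[6.7]{meyer}. Choose a real \(\varphi\) such that the average of \(\varphi(R)^2\) over the dilations is \(1\). Then \(a\) is the average of the product of \(a\varphi(R)\) and \(\varphi(R)\), which both lie in \(\overline{\Rel_G}\). So \(a\in\Sym\).
\end{proof}

\end{document}
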